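\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\S}{\mathbb S}
\newcommand{\Lie}{\mathcal L}
\newcommand{\X}{\mathcal X}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title{Growing modes for wave equations on black rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Localized energy estimates for the wave equation are known on Schwarzschild space-times of all dimensions. We show that on black rings, which are also asymptotically flat vacuum black holes, waves can instead grow exponentially. This happens for the scalar wave equation on all sufficiently thin, non-extremal, doubly spinning rings, and for the linearized Einstein equations on all sufficiently thin Emparan--Reall rings. We then prove that the latter rings are nonlinearly unstable.
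\end{abstract}

\maketitle

\section{Introduction}

A localized energy estimate bounds the energy that a wave keeps in a fixed region, integrated over all time, in terms of its initial energy. On Minkowski space-time such bounds go back to \cite{M}. On a black hole they must degenerate at the trapped rays, but even in this weakened form they are the basic linear input in the study of stability. In $1+3$ dimensions they hold on Schwarzschild and on all subextremal Kerr space-times; see, e.g., \cite{DR}, \cite{MMTT}, \cite{DRSR}. For the nonlinear stability of Kerr, see \cite{Hi}, \cite{Sz}.

Laul and Metcalfe \cite{LM} and Schlue \cite{Sc} proved localized energy estimates on the hyperspherical Schwarzschild space-times of every dimension. On $(1+4)$-dimensional Myers--Perry space-times they were obtained for small angular momenta in \cite{LMTT}. These space-times have no growing scalar modes \cite{CGPW}, and Price's law for them is the subject of \cite{Pe}. The horizon is a sphere in all of these results, and \cite{LM} leaves aside the other kinds of higher dimensional black holes.

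The principal asymptotically flat examples of another kind are the black rings of Emparan and Reall \cite{ER}, with horizon $\S^1\times\S^2$, and their doubly spinning generalizations \cite{PS}. A thin ring resembles a boosted black string. It has therefore been expected since \cite{ER} to inherit the instability of Gregory and Laflamme \cite{GL}; see also \cite{HM}. Dias \cite{Di} argued in the same way that a thin doubly spinning ring should amplify scalar waves. There is strong numerical evidence for gravitational instability \cite{SW}, \cite{FKT}. On the rigorous side, Collingbourne \cite{Co} proved the instability of the straight string, and Benomio \cite{Be} showed that on a class of rings scalar waves cannot decay uniformly at a rate better than logarithmic. We know of no earlier proof that a ring has a growing mode. The obstacles are that the equations do not separate and that the ergoregion rules out the usual variational arguments.

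The purpose of this article is to prove both predictions and to carry the gravitational one over to the full Einstein equations.

Up to scaling, the non-extremal rings are labelled by $0\le a<1$ and $R>1$. Here $R$ is essentially the ratio of the radii of $\S^1$ and $\S^2$, and $a$ measures the rotation of $\S^2$. The Emparan--Reall rings are those with $a=0$. Set $2M=1+a^2$, $\lambda=2M/R$, $\nu=a^2/R^2$. For $|x|\le1$, $y\le-1$ and $2\pi$-periodic $\phi,\psi$, the line element is \cite{PS}, \cite{ER2}
\begin{multline}\label{ring}
g=-\frac{\tilde H}{H}(dt+\Omega)^2+\frac{R^2}{(1-\nu)^2(x-y)^2}\Bigl[\frac{H\,dx^2}{(1-x^2)p(x)}+\frac{H\,dy^2}{(y^2-1)p(y)}\\
+\frac{B(y,x)}{\tilde H}(1-x^2)d\phi^2+\frac{B(x,y)}{\tilde H}(y^2-1)d\psi^2
+\frac{2\lambda\sqrt\nu J}{\tilde H}(x-y)(1-x^2)(y^2-1)d\phi\,d\psi\Bigr].
\end{multline}
Here $p(x)=1+\lambda x+\nu x^2$, $H=H(x,y)$, $\tilde H=H(y,x)$, and
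\begin{align*}
H(x,y)&=1+\lambda^2-\nu^2+2\lambda\nu(1-x^2)y+2\lambda x(1-\nu^2y^2)+\nu(1-\lambda^2-\nu^2)x^2y^2,\\
B(x,y)&=(1-x^2)p(x)(c_0+\lambda c_1y)+p(y)(2\lambda^2+\lambda c_2x+c_0x^2+\lambda c_3x^3+\nu c_4x^4),\\
J&=1+\lambda^2-\nu^2+2\lambda\nu(x+y)-\nu(1-\lambda^2-\nu^2)xy,\\
\Omega&=-\frac{\sqrt2R\lambda\sqrt{(1+\nu)^2-\lambda^2}}{\tilde H}\Bigl[\sqrt\nu\,y(1-x^2)\,d\phi+\frac{(1+y)Y}{1-\lambda+\nu}\,d\psi\Bigr],\\
Y&=1+\lambda-\nu+\nu(1-\lambda-\nu)x^2y+2\nu x(1-y),
\end{align*}
with constants
\begin{gather*}
c_0=((1-\nu)^2-\lambda^2)(1+\nu),\quad c_1=1-\lambda^2+2\nu-3\nu^2,\quad c_2=(1-\nu)^2+\lambda^2,\\
c_3=1-\lambda^2-3\nu^2+2\nu^3,\quad c_4=(1-\nu)(1-\lambda^2-\nu^2).
\end{gather*}
We put $r=-R/y$, so that the event horizon is $r=1$. Near it, $t,\psi,\phi$ will be shifted by functions of $r$ so that $g$ extends across the future horizon and the slices $t=\mathrm{const}$ are space-like. A \emph{mode} is a nonzero complex tensor field $u$ on $\{r\ge1\}$ which is smooth up to the future horizon, lies in every Sobolev space $H^N$ on $\{t=0\}$, and satisfies
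\[
\Lie_{\partial_t}u=-i\omega u,\qquad \Lie_{\partial_\psi}u=imu,\qquad \Lie_{\partial_\phi}u=iju,\qquad \Im\omega>0.
\]
Its energy, both total and localized, is a multiple of $e^{2t\Im\omega}$.

\begin{theorem}\label{thm1}
Let $0<a<1$. There are $\gamma>0$ and $R_0$ so that for every $R\ge R_0$ the scalar wave equation $\Box_gu=0$ has a mode solution with $\Im\omega\ge\gamma$.
\end{theorem}

\begin{theorem}\label{thm2}
There is $\varepsilon>0$ so that the following holds whenever $0\le a<\varepsilon$ and $R>1/\varepsilon$.

\emph{(a)} The linearized Einstein equations $D\Ric_g(h)=0$ have a transverse, traceless mode solution with $\Im\omega\ge\varepsilon$. It is not of the form $\Lie_\xi g$ for any smooth vector field $\xi$ on $\{r>1\}$.

\emph{(b)} For some $r_0<1$ and $t_0$, there is a smooth Ricci flat metric $\hat g$ on $\{t\le t_0,\ r\ge r_0\}$ with
\[
\hat g=g+\Re h+O(e^{2t\Im\omega}),\qquad t\to-\infty,
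\]
in every polynomially weighted Sobolev norm on the slices, together with all time derivatives. Moreover, there are an open set $U\Subset\{t<t_0,\ r>1\}$ and $\varepsilon_0>0$ so that no smooth metric within $\varepsilon_0$ of $\hat g$ in $C^1(\overline U)$ has three linearly independent commuting Killing fields.
\end{theorem}

Theorem \ref{thm1} excludes both energy boundedness and localized energy estimates, with any loss of derivatives. Theorem \ref{thm2}(b) is a statement of nonlinear instability. The data induced by $\hat g$ on $\{t=-T\}$ solve the constraints and tend to those of the ring as $T\to\infty$. Yet each of their developments contains $U$, where it is at distance at least $\varepsilon_0$ from every black ring and every Myers--Perry metric, in every gauge. Our thresholds are not explicit, and we say nothing about thick rings or about the end state.

The proofs start from the growing modes of the unboosted string found in \cite{Co} and \cite{SR}. A boost makes their wave number complex, so they do not close up around the ring. We recover a real wave number by a maximum principle in two complex variables. This is a form of Bochner's tube theorem \cite[\S2.5]{Ho}; that causality should make instability independent of the frame is argued in \cite{Ga}. We then move the modes to the ring by an estimate which is uniform in $R$. Its horizon part is the red shift estimate of \cite{DR}, used as in \cite{V}, \cite{W}. Modes were followed through a different singular limit in \cite{HX}. The passage to the nonlinear problem uses high order approximate solutions, as in \cite{Gr}.

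\section{The thin ring limit}

We take the following facts from \cite{PS}, \cite{ER2}, \cite{CCG}. The metric \eqref{ring} is Ricci flat. It is smooth across the axes $x=\pm1$, $y=-1$ and across the ergosurface $\tilde H=0$. The set $r=1$ is a nondegenerate Killing horizon, whose generator $K$ is $\partial_t$ plus a constant combination of $\partial_\psi$ and $\partial_\phi$. Below, $a$ stays in a compact subset of $[0,1)$ and $R$ is large.

Each of $p(x),p(y),H,\tilde H,B(x,y),B(y,x),J,Y$ has the form
\begin{equation}\label{poly}
1+\Pi(x,\lambda,\sqrt\nu,\lambda y,\sqrt\nu y),
\end{equation}
where the polynomial $\Pi$ vanishes when its last four arguments do. Only $B(y,x)$ requires a cancellation. Its coefficients of $y^2,y^3,y^4$ are
\begin{gather*}
\nu c_0(1+x^2)+\lambda x(c_0-(1-\nu)c_1),\qquad \lambda[c_3-c_0+\lambda x(c_3-c_1)+\nu c_3x^2],\\
\nu[c_4-c_0+\lambda x(c_4-c_1)+\nu c_4x^2],
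\end{gather*}
and each $c_i-1$ is a polynomial in $\lambda^2,\nu$ without constant term. We examine two regions.

\medskip
\noindent{\bf\em Case 1:} $r\ge r_1$, where $r_1$ is large.

Set
\[
X=\frac R{x-y}\bigl(\sqrt{1-x^2}\,e^{i\phi},\sqrt{y^2-1}\,e^{i\psi}\bigr)\in\C^2=\R^4.
\]
Then $|dX|^2=R^2(x-y)^{-2}\sigma$, where
\[
\sigma=\frac{dx^2}{1-x^2}+(1-x^2)d\phi^2+\frac{dy^2}{y^2-1}+(y^2-1)d\psi^2
\]
is the metric of $\S^2\times\mathbb H^2$. The forms $dx$, $dy/y$, $(1-x^2)d\phi$ and $(1+y)d\psi$ are bounded in $\sigma$, with all covariant derivatives. Since $\lambda|y|+\sqrt\nu|y|\lesssim1/r$, the functions \eqref{poly} are $1+O(1/r)$ in the same sense. Regularity of the axes says that $H/p(x)-B(y,x)/\tilde H$ vanishes at $x=\pm1$ and that $H/p(y)-B(x,y)/\tilde H$ vanishes at $y=-1$. Hence the bracket in \eqref{ring} is $\sigma+O(1/r)$ and $(x-y)\Omega/R=O(1/r)$, again with all derivatives.

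The conformal factor is $R/(x-y)=d_-d_+/2R\ge r/2$. Here $d_\mp$ are the least and greatest distances from $X$ to the circle $\{0\}\times R\,\S^1$. We have $d_-\gtrsim r$, and the derivatives of $\log(d_-d_+)$ of order $l\ge1$ are $O(d_-^{-l})$. Thus, in Cartesian components and uniformly in $R$,
\begin{equation}\label{far}
\bigl|\partial_X^\alpha\bigl(g+dt^2-|dX|^2\bigr)\bigr|\le C_\alpha/r.
\end{equation}
For a fixed ring, $(x,y)\to(-1,-1)$ as $|X|\to\infty$. The same formulas show that $g$ then tends to $-dt^2+c|dX|^2$ for some $c>0$, and that its derivatives tend to zero.

\medskip
\noindent{\bf\em Case 2:} $r$ bounded.

Put $x=\cos\theta$, $z=R\psi$, $\varrho^2=r^2+a^2\cos^2\theta$ and $D=(r-1)(r-a^2)$. Then $p(y)=D/r^2$. As $R\to\infty$, we have $p(x),J,Y\to1$ and
\begin{gather*}
H\to\frac{\varrho^2}{r^2},\qquad \tilde H\to\frac{\varrho^2-4Mr}{r^2},\qquad B(x,y)\to\frac{\varrho^2-2Mr}{r^2},\\
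B(y,x)\to\frac{D\varrho^2-2Mr(r^2+a^2)}{r^4}.
\end{gather*}
Substituting in \eqref{ring}, we find that $g$ tends to
\begin{multline*}
g_\infty=-dt^2+dz^2+\varrho^2\Bigl(\frac{dr^2}D+d\theta^2\Bigr)+(r^2+a^2)\sin^2\theta\,d\phi^2\\
+\frac{2Mr}{\varrho^2}\bigl(\sqrt2\,dt-dz-a\sin^2\theta\,d\phi\bigr)^2.
\end{multline*}
In the \emph{rest frame} $t'=\sqrt2t-z$, $z'=\sqrt2z-t$, this is the sum of the Kerr metric with parameters $(M,a)$ and $dz'^2$. We call it the string.

The convergence is smooth across the axes and the ergosurface. Indeed, the denominators $1-x^2$ and $\tilde H$ have simple zeros there, also in the limit. They divide the corresponding numerators because $g$ is smooth, and such a division preserves smooth convergence.

The horizon is treated in the same way. Write $(\xi^A)=(t,z,\phi)$, and let $\kappa$ be the surface gravity. The functions $g_{AB}$ and $(r-1)g_{rr}$ converge smoothly near $r=1$, and
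\[
g_{AB}K^B=O(r-1),\qquad g(K,K)+4\kappa^2(r-1)^2g_{rr}=O((r-1)^2).
\]
These relations determine $K$ and $\kappa$, which therefore converge. They also show that $g$ is smooth across $r=1$, and converges smoothly there, after $\xi^A$ is replaced by $\xi^A+f^A(r)$, provided that $f^A-K^A(2\kappa)^{-1}\log(r-1)$ is smooth and converges.

On the string we leave $z'$ unchanged and add $2Mr\chi\,dr/D$ to $dt'$ and $a\chi\,dr/D$ to $d\phi$. Here $0\le\chi(r)\le1$, $\chi=1$ near $r=1$, and $\chi=0$ for $r\ge2$. Then $g_\infty^{-1}(dt',dt')\le-1$, so the slices of every boosted time function, $t$ among them, are uniformly space-like. On the ring we use the same shift, corrected by the multiple of $\chi\log(r-1)$ that the previous paragraph requires.

In these coordinates, $g\to g_\infty$ smoothly on $\{r_0\le r\le r_2\}$ for some $r_0<1$ and every $r_2$. We choose $r_0$ so that $dt$ is time-like throughout and $g^{rr}<0$ for $r_0\le r<1$. Note that $g^{tr}>0$ near $r=1$.

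\section{A Fredholm estimate and the persistence of modes}

Let $A$ be $\Box_g$ on functions, $\Box_g$ on one-forms, or the operator
\[
(Lh)_{ab}=\Box_gh_{ab}+2R_{acbd}h^{cd}
\]
on symmetric two-tensors. We fix $j$, restrict to fields with the charges $m,j$, and define $P(\omega)u=e^{i\omega t}A(e^{-i\omega t}u)$ on $\{t=0,\ r\ge1\}$. We write $k=m/R$.

The norm $\|\cdot\|_N$ is the $H^N$ norm on the slice, divided by $\sqrt{2\pi R}$. It is formed with the Riemannian metric $g+2\mathbf n\otimes\mathbf n$, where $\mathbf n$ is the unit normal. For bounded $r$ we factor out $e^{ikz}$ and regard the components of $u$ as functions of $(r,\theta,\phi)$ on a shell in $\R^3$, using the frame formed by $dt$, $dz$ and the Cartesian differentials. For bounded $k$, the norm is uniformly equivalent to the $H^N$ norm of these functions on such a shell, and to $R^{-1/2}$ times the Euclidean $H^N$ norm on $r\ge r_1$.

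On the string we define modes and $P_\infty(\omega,k)$ likewise, with the factor $e^{ikz}$ and with norms per unit length in $z$. There we also allow complex $k$, subject to
\[
(\omega,k)\in\mathcal T=\{\Im\omega>|\Im k|\}.
\]
The set $\mathcal T$ is invariant under boosts, and $\omega^2-k^2=(\omega-k)(\omega+k)\notin[0,\infty)$ on it.

The flux through the horizon has the favorable sign, so the ordinary energy inequality bounds the growth of solutions to $Au=0$ by $e^{C_0t}$. By the previous section, $C_0$ is uniform in $R,m,j$. Hence
\begin{equation}\label{C0}
\text{there are no modes with $k$ real and $\Im\omega>C_0$.}
\end{equation}
On the string we may apply this in any boosted frame. Thus for each $v<1$ there is $C_v$ so that
\begin{equation}\label{Cv}
\text{there are no modes with $|\Im k|\le v\Im\omega$ and $\Im\omega\ge C_v$.}
\end{equation}

\begin{lemma}\label{est}
There is $N_0$, independent of $\omega$ and $k$, with the following property. Given $N\ge N_0$ and a compact subset of $\mathcal T$ containing $(\omega,k)$, there are $C,r_2$ so that
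\begin{equation}\label{main}
\|u\|_{N+1}\le C\bigl(\|Pu\|_N+\|u\|_{H^N(r\le r_2)}\bigr),\qquad u\in H^{N+2},
\end{equation}
on the string and on all rings with $R$ sufficiently large.
\end{lemma}

\begin{proof}
The condition $\Lie_{\partial_\phi}u=iju$ makes $\partial_\phi$ act on the components of $u$ as a constant matrix. Also, $g^{r\theta}=g^{A\theta}=0$. For bounded $r$ we may therefore write
\begin{equation}\label{reduced}
\tilde P:=(g^{\theta\theta})^{-1}P=(r-1)\alpha\,\partial_r^2+\Delta_{\S^2}+(b_0+b_1)\partial_r+E+c.
\end{equation}
Here $\alpha>0$ is a function, $b_0$ and $c$ are matrices, $E$ is a first order operator on $\S^2$, and
\[
b_1=2i(kg^{zr}-\omega g^{tr})/g^{\theta\theta}.
\]
The coefficients converge smoothly as $R\to\infty$, and $\alpha,b_0$ do not depend on $\omega,k$. We have $\Re b_1\ge0$ near $r=1$. For real $k$ this follows from $g^{tr}>0$. On the string it follows in the rest frame, where $g^{z'r}=0$. We now treat three regions.

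\medskip
\noindent{\bf\em Case 1:} $u$ is supported in $1\le r<1+\delta$.

Choose $\delta$ so that $\Re b_1\ge0$ and $\partial_r((r-1)\alpha)\ge\alpha_0>0$ here. The function $w=\partial_r^Nu$ solves
\[
(r-1)\alpha\,\partial_r^2w+\bigl(N\partial_r((r-1)\alpha)+b_0+b_1\bigr)\partial_rw+\Delta_{\S^2}w+Ew=F,
\]
where $\|F\|_{L^2}\lesssim\|Pu\|_N+\|u\|_N$. Multiply by $\partial_r\bar w$, integrate, and take real parts. The only boundary term is $\frac12\int_{r=1}|\nabla_{\S^2}w|^2\ge0$, so
\[
\bigl((N-\tfrac12)\alpha_0-\sup|b_0|\bigr)\|\partial_rw\|_{L^2}\lesssim\|\nabla_{\S^2}w\|_{L^2}+\|F\|_{L^2}.
\]
We fix $N_0$ so that the coefficient on the left is positive. Multiplying by $\bar w$ instead gives
\[
\|\nabla_{\S^2}w\|_{L^2}^2\lesssim\bigl(\|\partial_rw\|_{L^2}+\|F\|_{L^2}+\|w\|_{L^2}\bigr)\|w\|_{L^2}.
\]
Together these bound $\partial_r^{N+1}u$ and $\nabla_{\S^2}\partial_r^Nu$ by $\|Pu\|_N+\|u\|_N$. For $i+l=N-1$, equation \eqref{reduced} and ellipticity on $\S^2$ yield
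\[
\|\partial_r^iu\|_{L^2_rH^{l+2}(\S^2)}\lesssim\|\partial_r^{i+2}u\|_{L^2_rH^l(\S^2)}+\|Pu\|_N+\|u\|_N.
\]
Downward induction on $i$ bounds the remaining derivatives of order $N+1$.

\medskip
\noindent{\bf\em Case 2:} $u$ is supported in $r\ge r_1$.

On the ring, the Fourier transform in $\R^4$ gives $\|u\|_{N+2}\lesssim\|(\Delta_X+\omega^2)u\|_N$. By \eqref{far},
\[
\|(P-\Delta_X-\omega^2)u\|_N\lesssim r_1^{-1}\|u\|_{N+2}.
\]
For $r_1$ large we get $\|u\|_{N+2}\lesssim\|Pu\|_N$. On the string the same argument applies to $\Delta+\omega^2-k^2$ on $\R^3$.

\medskip
\noindent{\bf\em Case 3:} the region $1+\delta/4\le r\le4r_1$.

Here \eqref{reduced} is uniformly elliptic, including in the ergoregion. Interior estimates bound the $H^{N+1}$ norm of an arbitrary $u$ on this shell by the right side of \eqref{main}, with $r_2=5r_1$. This also controls the commutators with the radial cutoffs that reduce us to Cases 1 and 2.
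\end{proof}

On a fixed ring, \eqref{main} holds for all $m$ and all $\Im\omega>0$, with nonuniform constants and with the last norm taken over some compact set. To see this, apply Case 2 only near spatial infinity, where $g$ approaches a constant metric. In the rest of $\{r\ge r_1\}$ the field $\partial_t$ is time-like, so $P$ is elliptic.

Let $\X^N$ be the closure of $H^{N+2}$ in the norm $\|u\|_{N+1}+\|Pu\|_N$. Changing $\omega$, or $k$ on the string, changes $P$ by a first order operator. So $\X^N$ does not depend on these parameters, and $P:\X^N\to H^N$ depends on them holomorphically.

\begin{lemma}\label{fred}
For $N\ge N_0$, the map $P:\X^N\to H^N$ is Fredholm of index zero, for $\Im\omega>0$ on a ring and for $(\omega,k)\in\mathcal T$ on the string. Its nonzero kernel elements are precisely the modes. For fixed real $k$, the frequencies of modes are discrete.
\end{lemma}

\begin{proof}
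By \eqref{main} and Rellich's theorem, $P$ has finite dimensional kernel and closed range. Its index is therefore constant on the connected set of parameters.

Take $k$ real and $\Im\omega$ large, depending on $N$. The energy inequality shows that $P$ is injective. Given $f\in H^{N+1}$, solve $Av=0$ with $v=0$ and $g^{tt}\partial_tv=f$ at $t=0$. By the higher order energy inequalities, $\int_0^\infty e^{i\omega t}v\,dt$ lies in $H^{N+2}$, and $P$ maps it to $f$. So the range is dense, and $P$ is invertible. This gives index zero, and discreteness follows from the analytic Fredholm theorem.

Since $H^{N+1}$ is dense in $H^N$, the cokernel at level $N$ has dimension at most that at level $N+1$. As the index vanishes, the same is true of the kernels. But $\X^{N+1}\subset\X^N$, so the kernels coincide for all $N\ge N_0$.
\end{proof}

We can now compare the ring with the string. Let $a_n\to a<1$, $R_n\to\infty$ and $m_n/R_n\to k\in\R$, and let $P_n$ be the corresponding operators.

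\begin{lemma}\label{persist}
Let $\Im\omega_0>0$.

\emph{(i)} If the string has no mode at $(\omega_0,k)$ and $\omega_n\to\omega_0$, then $P_n(\omega_n)$ is invertible for large $n$, with uniformly bounded inverse $H^N\to H^{N+1}$ for each $N>N_0$.

\emph{(ii)} If the string has a mode at $(\omega_0,k)$, then for large $n$ the rings have modes with charges $m_n,j$ and frequencies $\omega_n\to\omega_0$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{fred} it suffices to prove a uniform lower bound. Suppose that, along a subsequence, $\|u_n\|_{N+1}=1$ and $\|P_n(\omega_n)u_n\|_N\to0$. By \eqref{main}, the $H^N(r\le r_2)$ norm of $u_n$ is bounded below. A further subsequence converges on every shell, weakly in $H^{N+1}$ and strongly in $H^N$, to some $u\ne0$ with $P_\infty(\omega_0,k)u=0$. The norms on the rings converge on every shell to the norm on the string, so $\|u\|_{N+1}\le1$. Then $u\in\X^{N-1}$, and $u$ is a mode, contrary to assumption.

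(ii) Take any closed disc about $\omega_0$ in the upper half plane which contains no other frequency of the string. By (i) and compactness, $\|P_n(\omega)^{-1}\|\le C$ on its boundary for large $n$. Suppose that infinitely many of the rings have no mode in the disc. For these, $P_n^{-1}$ is holomorphic in the disc, so $\|P_n(\omega_0)^{-1}\|\le C$ by the maximum principle.

Let $u$ be the mode of the string, and let $\chi$ be a cutoff equal to one near $0$. Apply the last bound to $\chi(r/s)u$, viewed as a field on the ring with charge $m_n$. Letting $n\to\infty$ gives
\[
\|\chi(r/s)u\|_{N+1}\le C\|[P_\infty,\chi(r/s)]u\|_N.
\]
Letting $s\to\infty$ gives $u=0$, a contradiction.
\end{proof}

\section{Construction of the growing modes}

We shall use two published results. In both, the solution is smooth up to the future horizon and decays exponentially as $r\to\infty$, and hence is a mode in our sense.
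\begin{itemize}
\item \cite{SR}: On each subextremal Kerr space-time with $a\ne0$, there are masses $\mu>0$ for which $(\Box-\mu^2)u=0$ has a nonzero solution $e^{-i\omega't'+ij\phi}u_0(r,\theta)$ with $\Im\omega'>0$. Multiplied by $e^{i\mu z'}$, it solves the scalar wave equation on the string.
\item \cite{Co}: On the string with $a=0$, for $|k'|\in[\frac3{20M},\frac8{20M}]$, the linearized Einstein equations have a nonzero, spherically symmetric, transverse traceless solution proportional to $e^{\mu t'+ik'z'}$ with $\mu>0$. It solves $Lh=0$ and has $j=0$.
\end{itemize}
The frequencies in the frame of the ring are $\omega=\sqrt2\omega'+k'$ and $k=\omega'+\sqrt2k'$. So these modes have $\Im k=\Im\omega/\sqrt2>0$, and Lemma \ref{persist} does not apply to them. The next lemma removes this difficulty.

\begin{lemma}\label{boost}
If $A$ has a mode on the string with $(\omega,k)\in\mathcal T$ and $\Im k>0$, then it has a mode with the same $j$ and with $k$ real.
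\end{lemma}

\begin{proof}
Let $\mathcal V\subset\mathcal T$ be the set of $\zeta=(\omega,k)$ at which there is a mode. By Lemma \ref{fred} and a finite dimensional reduction, $\mathcal V$ is locally the zero set of one holomorphic function of two variables. Thus it is relatively closed, and each of its points is the center of a nonconstant holomorphic disc lying in $\mathcal V$.

Suppose that $\mathcal V$ contains no point with $k$ real, and let $\zeta^*\in\mathcal V$ be the given point. Choose $v<1$ with $\Im k^*<v\Im\omega^*$, and choose $C>\max(C_v,\Im\omega^*)$. For small $\delta>0$, the point $\Im\zeta^*$ is interior to the closed triangle $\Theta$ with vertices
\[
(\delta,0),\qquad(C,0),\qquad(C,vC).
\]
No $\zeta\in\mathcal V$ has $\Im\zeta$ on the horizontal side, by assumption, or on the vertical side, by \eqref{Cv}. Let $\ell$ be an affine function which vanishes on the third side and is positive inside $\Theta$. For $\eta>0$ set
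\[
\Phi(\zeta)=\ell(\Im\zeta)+\eta\bigl(2|\Im\zeta|^2-|\Re\zeta|^2\bigr).
\]
This function is strictly plurisubharmonic. It attains a maximum on $\mathcal V\cap\{\Im\zeta\in\Theta\}$, since it tends to $-\infty$ as $|\Re\zeta|\to\infty$. Over the third side $\Phi\le4\eta C^2$, which is less than $\Phi(\zeta^*)$ when $\eta$ is small. So the maximum occurs over the interior of $\Theta$. But a strictly plurisubharmonic function has no local maximum on a nonconstant holomorphic disc.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm1}:} By \cite{SR} and Lemma \ref{boost}, the string has a scalar mode at some $(\omega_0,k)$ with $k$ real. Given any sequence $R_n\to\infty$, choose integers $m_n$ with $m_n/R_n\to k$ and apply Lemma \ref{persist}(ii). The theorem follows with $\gamma=\frac12\Im\omega_0$. \qed

\medskip
For the Einstein equations we also have to verify the gauge condition. This rests on the following observation.

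\begin{lemma}\label{vector}
On the string with $a=0$, the operator $\Box$ has no modes with $k$ real, either on functions or on one-forms.
\end{lemma}

\begin{proof}
The Killing field $\partial_{t'}$ is time-like for $r>1$ and null on $r=1$. For a scalar wave or a Maxwell field, its energy through $\{t=\mathrm{const}\}$, per unit length in $z$, is therefore positive definite and nonincreasing. For a mode this energy is a multiple of $e^{2t\Im\omega}$, so it vanishes. This settles the scalar case.

If $\Box V=0$ for a one-form mode $V$, then $\operatorname{div}V$ solves the scalar equation and so vanishes. Then $dV$ is a Maxwell field, and $dV=0$. By Cartan's formula, $V=df$ with $f=V(\partial_t)/(-i\omega)$. Since $\Box f=\operatorname{div}V=0$, we get $f=0$.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm2}(a):} We take $j=0$. Let $\gamma_*$ be the supremum of $\Im\omega$ over the modes of $L$ with real $k$ on the string with $a=0$. By \cite{Co}, Lemma \ref{boost} and \eqref{C0}, we have $0<\gamma_*\le C_0$. Fix one such mode $(\omega_0,k_0)$ with
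\begin{equation}\label{half}
\Im\omega_0>\gamma_*/2.
\end{equation}
It suffices to prove both parts of the theorem for large $n$ along an arbitrary sequence with $a_n\to0$ and $R_n\to\infty$. Choose integers $m_n\ne0$ with $m_n/R_n\to k_0$. Lemma \ref{persist}(ii) provides modes $h$ with $Lh=0$ and $\omega=\omega_n\to\omega_0$. We drop the index $n$.

Set $V(h)=\operatorname{div}h-\frac12d\operatorname{tr}h$. On a Ricci flat space-time,
\[
D\Ric_g(h)_{ab}=-\tfrac12(Lh)_{ab}+\nabla_{(a}V(h)_{b)},\quad V(Lh)=\Box V(h),\quad\operatorname{tr}Lh=\Box\operatorname{tr}h.
\]
By Lemmas \ref{vector} and \ref{persist}(i), the ring has no scalar or one-form modes with this frequency and these charges. Hence $V(h)=0$, $\operatorname{tr}h=0$ and $D\Ric_g(h)=0$.

Suppose now that $h=\Lie_\xi g$ on $\{r>1\}$. Every vector field satisfies an identity of the form
\begin{equation}\label{transport}
\nabla^2\xi=\mathrm{Riem}*\xi+g*g^{-1}*\nabla(\Lie_\xi g).
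\end{equation}
Along curves, this is a linear ordinary differential equation for $(\xi,\nabla\xi)$. It shows that our $\xi$ extends smoothly to $r=1$. It also shows that the complex Killing fields form a finite dimensional space $\mathfrak k_\C$, and that each is determined by its restriction to any open set.

For any $\xi$ with $\Lie_{\partial_t}\xi=-i\omega\xi$, \eqref{far} and \eqref{transport} give, for $r\ge r_1$,
\[
|\omega||\xi|\lesssim|\nabla\xi|+r^{-1}|\xi|,\qquad|\omega||\nabla\xi|\lesssim r^{-1}(|\xi|+|\nabla\xi|)+|\nabla\Lie_\xi g|.
\]
Increasing $r_1$ by an amount independent of $n$, we obtain
\begin{equation}\label{xi}
|\xi|+|\nabla\xi|\lesssim|\nabla\Lie_\xi g|,\qquad r\ge r_1.
\end{equation}
In particular, $-i\omega$ is not an eigenvalue of $\Lie_{\partial_t}$ on $\mathfrak k_\C$.

The commuting operators $\Lie_{\partial_t},\Lie_{\partial_\psi},\Lie_{\partial_\phi}$ preserve $\C\xi+\mathfrak k_\C$, and act on its quotient by $\mathfrak k_\C$ as $-i\omega$, $im$, $0$. After adding a Killing field, we may thus assume that $\xi$ is a joint eigenvector with these eigenvalues. By \eqref{xi}, $\xi\in H^1$. Moreover $\Box\xi=V(h)=0$, so $\xi$ lies in every $H^N$ by ellipticity in $r\ge r_1$. Then $\xi$ is a one-form mode, which we have excluded. \qed

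\section{A Korn inequality and the nonlinear problem}

We continue with the rings and modes of the last proof. For integers $l,l'\ge0$, call a field of \emph{type} $(l,l')$ if it has frequency $l\omega-l'\bar\omega$ and charges $(l-l')m$, $0$. We first claim that, once $n$ is large,
\begin{equation}\label{nonres}
\begin{gathered}
\text{$L$ has no mode of type $(l,l')$ with $l+l'\ge2$,}\\
\text{$\Box$ has no one-form mode of type $(l,l')$ with $l+l'\ge1$.}
\end{gathered}
\end{equation}
The frequency has imaginary part $(l+l')\Im\omega$. So \eqref{C0} disposes of all but a finite set of types, which is independent of $n$. For those we apply Lemma \ref{persist}(i), together with \eqref{half} and Lemma \ref{vector}. From now on the ring is fixed.

Since the horizon moves under perturbation, we must work slightly inside it. Let $\mathcal S$ denote the smooth fields on $\{t=0,\ r\ge r_0\}$ which decay, with all derivatives, faster than any power of $|X|$.

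\begin{lemma}\label{inside}
Fix the charges, and let $\Im\omega>0$ and $f\in\mathcal S$. Every solution $u\in\bigcap_NH^N$ of $P(\omega)u=f$ on $\{r\ge1\}$ extends uniquely to a solution in $\mathcal S$.
\end{lemma}

\begin{proof}
For the decay, apply the estimate of Case 2 in Lemma \ref{est} near infinity to $|X|(1+\delta|X|)^{-1}u$. The derivatives of this weight are bounded uniformly in $\delta$. We may thus let $\delta\to0$, and then iterate.

The extension is a familiar step in Vasy's method; cf.\ \cite{Z}. Subtracting any smooth extension of $u$, we are reduced to solving $\tilde Pv=F$ in $r\le1$, where $F$ and $v$ vanish to infinite order at $r=1$. For $r<1$, \eqref{reduced} is hyperbolic with $s=1-r$ as time. The energy
\[
e(s)=\int_{\S^2}s\alpha|\partial_rv|^2+|\nabla_{\S^2}v|^2+s^{-1}|v|^2
\]
satisfies $e'\le Cs^{-1}(e+\|F\|_{L^2(\S^2)}^2)$. Gronwall's inequality gives uniqueness. For existence, solve with zero data at $s=s_1$. The same inequality, and its analogs for derivatives of $v$, give bounds $O(s^N)$ for every $N$, uniformly in $s_1$. Now let $s_1\to0$.
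\end{proof}

\noindent{\em Construction of $\hat g$:} For $\hat g=g+u$, define
\[
W_a=\hat g_{ab}\hat g^{cd}(\hat\Gamma^b_{cd}-\Gamma^b_{cd}),\qquad\mathcal P(u)_{ab}=\Ric(\hat g)_{ab}-\hat\nabla_{(a}W_{b)}.
\]
Then $\mathcal P(u)=0$ is a quasilinear wave system with principal part $-\frac12\hat g^{ab}\nabla_a\nabla_bu$. Its linearization is $-\frac12L$, and it is invariant under the symmetries of $g$.

We look for a formal solution $\sum_{l+l'\ge1}u_{ll'}$, where $u_{ll'}$ has type $(l,l')$ and restricts to an element of $\mathcal S$. We start from $u_{10}=h/2$ and $u_{01}=\bar h/2$, extended by Lemma \ref{inside}. For $l+l'\ge2$, the equation reads $Lu_{ll'}=f_{ll'}$, where $f_{ll'}$ has type $(l,l')$ and is a finite sum of products of earlier terms and their derivatives. By \eqref{nonres} and Lemmas \ref{fred} and \ref{inside}, it has a unique solution. Uniqueness also gives $u_{l'l}=\bar u_{ll'}$.

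The term $u_{ll'}$ is $O(e^{(l+l')t\Im\omega})$. Borel summation in $e^{t\Im\omega}$ therefore yields a real field $u_{\rm app}$ which has this expansion as $t\to-\infty$. It satisfies $\mathcal P(u_{\rm app})=O(e^{Nt})$ for every $N$, in every weighted Sobolev norm.

Now solve $\mathcal P(u_{\rm app}+w)=0$ with zero Cauchy data for $w$ at $t=-T$. While the perturbation is small, $r=r_0$ is a space-like outflow boundary, so no boundary condition is needed. Let $|||w|||_s$ be the norm of $\langle X\rangle^s(w,\partial_tw)$ in $H^{s+1}\times H^s$, with $s\ge5$. As long as $u_{\rm app}$ and $|||w|||_5$ are small, the standard tame energy estimates give
\[
|||w(t)|||_s\le C_s\int_{-T}^te^{C_s(t-\tau)}\|\langle X\rangle^s\mathcal P(u_{\rm app})(\tau)\|_{H^s}\,d\tau\le C_{s,N}e^{Nt}
\]
for every $N$, uniformly in $T$. By continuity, the solution exists up to a time $t_0$ which is independent of $T$. A subsequence converges as $T\to\infty$. We obtain a smooth solution $\hat g=g+u_{\rm app}+w$ on $\{t\le t_0\}$ with $w=O(e^{Nt})$ for every $N$.

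By the contracted Bianchi identity,
\[
\Box_{\hat g}W+\Ric(\hat g)\cdot W=0.
\]
As $t\to-\infty$, $W$ has an expansion in terms $W_{ll'}$ of type $(l,l')$. Terms with the same value of $l+l'$ have distinct charges, because $m\ne0$. A nonzero term with $l+l'$ minimal would thus solve $\Box_gW_{ll'}=0$. This is impossible by \eqref{nonres} and the uniqueness in Lemma \ref{inside}. So $W=O(e^{Nt})$ for every $N$. The energy inequality on $[-T,t]$, with $T\to\infty$, now gives $W=0$. Hence $\Ric(\hat g)=0$, and $\hat g$ has the asserted asymptotics.

\medskip
\noindent{\em The loss of symmetry:} It remains to prove the last assertion of Theorem \ref{thm2}(b). Let
\[
U_s=\{|t|<s,\ r>1+1/s,\ |X|<s\}.
\]
We say that a tensor is pure gauge on a set if it equals $\Lie_\xi g$ there for some $\xi$. For large $s$, the mode $h$ is not pure gauge on $U_s$. Otherwise the solutions of $\Lie_\xi g=h$ on $U_s$ would form, under restriction, a decreasing family of nonempty finite dimensional affine spaces. This family would stabilize and produce a solution on $\{r>1\}$, contradicting part (a). Fix such a large $s$, and write $U'=U_s$.

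Let $\mathfrak k$ be the space of real Killing fields of $g$ on $U'$. On a connected open subset of the string with $a=0$, the Killing algebra is $\R^2\oplus\mathfrak{so}(3)$, and the centralizer of $\partial_\phi$ has dimension three. By \eqref{transport}, normalized Killing fields of the rings subconverge on a fixed such set to Killing fields of the string. Having taken $n$ large, we may therefore assume that
\begin{equation}\label{dim}
\dim\mathfrak k\le5,\qquad\dim\{Z\in\mathfrak k:[Z,\partial_\phi]=0\}\le3.
\end{equation}

Let $\hat g_T$ be the pullback of $\hat g$ by $t\mapsto t-T$, and set $\delta_T=e^{-T\Im\omega}$. Suppose that the assertion fails for every translate of $U'$ and every $\varepsilon_0$. Then there are smooth metrics $g_T$ on $\overline{U'}$, each with three independent commuting Killing fields, such that $\|g_T-\hat g_T\|_{C^1}=o(\delta_T)$ as $T\to\infty$. Passing to a sequence, and multiplying $h$ by a constant of modulus one, we have
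\begin{equation}\label{gT}
g_T=g+\delta_T\Re h+o(\delta_T)\qquad\text{in }C^1(\overline{U'}).
\end{equation}

In coordinates, $(\Lie_\xi g)_{ab}$ is $\partial_a\xi_b+\partial_b\xi_a$ plus terms of order zero, whatever the signature. Korn's inequality and Rellich's theorem thus give
\begin{equation}\label{korn}
\|\xi\|_{H^1(U')}\lesssim\|\Lie_\xi g\|_{L^2(U')}\qquad\text{for }\xi\perp\mathfrak k.
\end{equation}
Let $Z_T$ be a Killing field of $g_T$ with unit norm in $H^1$, and let $\xi_T$ be its component orthogonal to $\mathfrak k$. By \eqref{gT},
\[
\Lie_{\xi_T}g=-\delta_T\Lie_{Z_T}\Re h+o(\delta_T)\qquad\text{in }L^2.
\]
Then \eqref{korn} gives $\|\xi_T\|_{H^1}\lesssim\delta_T$. Along a subsequence, $Z_T\to Z\in\mathfrak k$ in $H^1$ and $\xi_T/\delta_T\rightharpoonup\xi$, where $\Lie_\xi g=-\Lie_Z\Re h$. By \eqref{transport}, $\xi$ is smooth. Applying this to orthonormal bases of the commuting fields, we find that
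\[
\mathfrak s=\{Z\in\mathfrak k:\Lie_Z\Re h\text{ is pure gauge on }U'\}
\]
contains a three dimensional abelian subalgebra.

On the other hand, $\mathfrak s$ meets the span of $\partial_t$ and $\partial_\psi$ only in $0$. Indeed, if $\beta_1\partial_t+\beta_2\partial_\psi\in\mathfrak s$, then $\Re(ch)$ is pure gauge, where $c=-i\beta_1\omega+i\beta_2m$. Applying $\Lie_{\partial_\psi}$ shows that $\Im(ch)$ is pure gauge as well. So $c=0$. Since $\Im\omega\ne0$ and $m\ne0$, this forces $\beta_1=\beta_2=0$.

By the first bound in \eqref{dim}, $\mathfrak s$ is then itself three dimensional and abelian, and
\[
\mathfrak k=\mathfrak s\oplus\R\partial_t\oplus\R\partial_\psi.
\]
But $\partial_\phi\in\mathfrak s$, because $j=0$. Hence $\partial_\phi$ commutes with all of the five dimensional space $\mathfrak k$. This contradicts the second bound in \eqref{dim}, and the proof of Theorem \ref{thm2} is complete. \qed

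\begin{thebibliography}{99}
\bibitem{Be} G. Benomio, \emph{The stable trapping phenomenon for black strings and black rings and its obstructions on the decay of linear waves}, Anal. PDE 14 (2021).
\bibitem{CCG} P. Chru\'sciel, J. Cortier, A. Garc\'ia-Parrado G\'omez-Lobo, \emph{On the global structure of the Pomeransky--Senkov black holes}, Adv. Theor. Math. Phys. 14 (2010).
\bibitem{Co} S. Collingbourne, \emph{The Gregory--Laflamme instability of the Schwarzschild black string exterior}, J. Math. Phys. 62 (2021).
\bibitem{CGPW} M. Cveti\v c, G. Gibbons, C. Pope, B. Whiting, \emph{Mode stability for massless scalars in five-dimensional black hole backgrounds}, arXiv:2207.01653.
\bibitem{DR} M. Dafermos, I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{DRSR} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
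\bibitem{Di} \'O. Dias, \emph{Superradiant instability of large radius doubly spinning black rings}, Phys. Rev. D 73 (2006).
\bibitem{ER} R. Emparan, H. Reall, \emph{A rotating black ring solution in five dimensions}, Phys. Rev. Lett. 88 (2002).
\bibitem{ER2} R. Emparan, H. Reall, \emph{Black holes in higher dimensions}, Living Rev. Relativ. 11 (2008).
\bibitem{FKT} P. Figueras, M. Kunesch, S. Tunyasuvunakool, \emph{End point of black ring instabilities and the weak cosmic censorship conjecture}, Phys. Rev. Lett. 116 (2016).
\bibitem{Ga} L. Gavassino, \emph{Can we make sense of dissipation without causality?}, Phys. Rev. X 12 (2022).
\bibitem{GL} R. Gregory, R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993).
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Hi} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
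\bibitem{HX} P. Hintz, Y. Xie, \emph{Quasinormal modes of small Schwarzschild--de Sitter black holes}, J. Math. Phys. 63 (2022).
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, North-Holland, 1990.
\bibitem{HM} J. Hovdebo, R. Myers, \emph{Black rings, boosted strings, and Gregory--Laflamme instability}, Phys. Rev. D 73 (2006).
\bibitem{LM} P. Laul, J. Metcalfe, \emph{Localized energy estimates for wave equations on high-dimensional Schwarzschild space-times}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{LMTT} P. Laul, J. Metcalfe, S. Tikare, M. Tohaneanu, \emph{Localized energy estimates for wave equations on $(1+4)$-dimensional Myers--Perry space-times}, SIAM J. Math. Anal. 47 (2015).
\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, M. Tohaneanu, \emph{Strichartz estimates on Schwarzschild black hole backgrounds}, Comm. Math. Phys. 293 (2010).
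\bibitem{M} C. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. Ser. A 306 (1968).
\bibitem{Pe} P.-B. Peters, \emph{Price's law for scalar waves on $1+4$ dimensional subextremal Myers--Perry spacetimes}, arXiv:2610.33812.
\bibitem{PS} A. Pomeransky, R. Sen'kov, \emph{Black ring with two angular momenta}, arXiv:hep-th/0612005.
\bibitem{SW} J. Santos, B. Way, \emph{Neutral black rings in five dimensions are unstable}, Phys. Rev. Lett. 114 (2015).
\bibitem{Sc} V. Schlue, \emph{Decay of linear waves on higher-dimensional Schwarzschild black holes}, Anal. PDE 6 (2013).
\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes}, Comm. Math. Phys. 329 (2014).
\bibitem{Sz} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.
\bibitem{V} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).
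\bibitem{W} C. Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. 333 (2015).
\bibitem{Z} M. Zworski, \emph{Resonances for asymptotically hyperbolic manifolds: Vasy's method revisited}, J. Spectr. Theory 6 (2016).
\end{thebibliography}

\end{document}
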